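\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inviscid limit with a prepared boundary layer]
{Inviscid limit for the three-dimensional Navier--Stokes equations with a prepared boundary layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $H^3$ solution of the three-dimensional Euler equations over a flat periodic wall is a limit, in the energy norm, of regular solutions of the unforced Navier--Stokes equations with the no-slip condition. The time of convergence is bounded below in terms of the $H^3$ norm. No analyticity, symmetry or monotonicity of the Euler flow is assumed. The viscous initial data are suitably chosen and converge in $L^2$. The boundary layer is stabilized by a thin fast stream along the wall, which is joined to the outer flow by a logarithmic shear layer.
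\end{abstract}

\maketitle

\section{Introduction and Main Results}

At high Reynolds number, a viscous fluid is expected to move like an ideal one outside a thin layer along the wall. This paper addresses the question of which three-dimensional ideal flows actually arise in this way.

Let $\Omega=\{(x,y):x\in\T^2,\ y>0\}$, and write vectors as $u=(u_h,u_3)$. We consider the Navier--Stokes equations
\begin{equation}\label{NS}
\p_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\quad \dv u^\nu=0,\quad u^\nu|_{y=0}=0,\quad u^\nu|_{t=0}=u_0^\nu,
\end{equation}
whose formal limit is the Euler system
\begin{equation}\label{Eu}
\p_tu^E+u^E\cdot\nabla u^E+\nabla p^E=0,\qquad \dv u^E=0,\qquad u^E_3|_{y=0}=0.
\end{equation}
Put $U=u_h^E|_{y=0}$ and $P=p^E|_{y=0}$. The slip velocity $U$ is one solution of the wall equation
\begin{equation}\label{wall}
\p_tW+W\cdot\nabla_xW+\nabla_xP=0\qquad\text{on }\T^2 .
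\end{equation}
Since $U\neq0$ in general, Prandtl's theory adds to $u^E$ a layer $(b(t,x,y/\sqrt\nu),0)$. In particular it predicts
\begin{equation}\label{lim}
\mathcal I(\nu):=\sup_{0\le t\le T}\|u^\nu-u^E\|_{L^2(\Omega)}^2+\nu\int_0^T\|\nabla u^\nu\|_{L^2(\Omega)}^2\,dt\longrightarrow0 .
\end{equation}

We recall what is known. Kato \cite{Kato} studied data with $u_0^\nu\to u^E(0)$ in $L^2$. He showed that \eqref{lim} holds if and only if the dissipation vanishes in a layer of width $\nu$. Vasseur and Yang \cite{VY} bounded the possible defect by the cube of the slip velocity. Convergence itself was proved for analytic data by Sammartino and Caflisch \cite{SC}; see also \cite{WWZ,NN}. It suffices that the vorticity vanish near the wall \cite{M,FTZ}, or that the data be analytic there \cite{KVW,W,BNNT}. In all these results the time of convergence tends to zero with the radius of analyticity, so they give nothing for a Sobolev flow by approximation. In two dimensions, concave layers are stable in a Gevrey class \cite{GMM1,GMM2}, while the expansion is unstable in Sobolev spaces \cite{G,GN}. The Prandtl equations themselves can blow up \cite{EE}. In three dimensions they are locally well-posed in the Gevrey class 2 \cite{LMY}, and in general linearly ill-posed in Sobolev spaces \cite{LWY}.

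For a conducting fluid the situation is better. Liu, Xie and Yang \cite{LXY} justified the expansion in Sobolev spaces for two-dimensional MHD, for a short time, when the tangential magnetic field does not vanish on the wall. They pointed out that the corresponding problem without a magnetic field is open. We show that, even in three dimensions, the fluid can carry its own stabilizing mechanism in a part of the initial data whose energy tends to zero.

\begin{thm}\label{main}
Let $u^E\in C([0,T];H^3(\Omega))$ solve \eqref{Eu}, and suppose that
\begin{equation}\label{cond}
T\|\nabla_xU(0)\|_{L^\infty(\T^2)}+T^2\|\nabla_x^2P\|_{L^\infty([0,T]\times\T^2)}<1,
\end{equation}
where matrices carry the operator norm. Then for all small $\nu$ there are smooth divergence free data $u_0^\nu$, vanishing on the wall, such that:
\begin{enumerate}[i)]
\item $u_0^\nu\to u^E(0)$ in $L^2(\Omega)$, and in $H^3(\{y>d\})$ for every $d>0$;
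\item problem \eqref{NS} has a strong solution on $[0,T]$, which is its only Leray--Hopf solution there;
\item the inviscid limit \eqref{lim} holds.
\end{enumerate}
\end{thm}

Since $\|\nabla^2p^E\|_{L^\infty}\lesssim\|u^E\|_{H^3}^2$, the theorem applies to \emph{every} divergence free $u_0\in H^3$ tangent to the wall, with $T=c/\|u_0\|_{H^3}$ and an absolute constant $c>0$.

We deduce it from a more precise result, in which the time does not depend on the radius of analyticity. Call $u^E$ \emph{analytic} if $\sup_t\|\p^\alpha_{x,y}u^E\|_{L^2}\le M^{|\alpha|+1}|\alpha|!$ for some $M$ and all $\alpha$.

\begin{thm}\label{ana}
Let $u^E$ be an analytic solution of \eqref{Eu} satisfying \eqref{cond}, and let $\beta>0$. There are a bounded profile $b(t,x,Y)=O(Y^{-2})$, independent of $\nu$, and uniformly bounded data $u_0^\nu$ as in Theorem \ref{main}, such that for all small $\nu$
\[
\mathcal I(\nu)\le C\sqrt\nu,\qquad \big\|u^\nu-u^E-\big(b(t,x,y/\sqrt\nu),0\big)\big\|_{L^4(0,T;L^\infty(\Omega))}\le\beta .
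\]
\end{thm}

\begin{rem}
The data $u_0^\nu$ are part of the conclusion. We do not prove \eqref{lim} for all convergent data, nor for a Sobolev datum independent of $\nu$. Theorem \ref{main} does show that, on this time interval, a failure of \eqref{lim} can never be forced by the Euler flow alone.
\end{rem}

\begin{rem}
Condition \eqref{cond} involves only traces on the wall. It is used once, in Lemma \ref{lemwall}, to exclude caustics for a family of solutions of \eqref{wall}. We do not know whether it can be removed.
\end{rem}

Let us explain the mechanism. Instabilities of a boundary layer consume tangential analyticity at a rate comparable to the velocity jump across the layer. We construct a layer for which this rate is arbitrarily small. It has two parts.

Next to the wall the fluid moves with a large speed $V$ in a Diophantine direction. The pressure gradient then averages out, and the viscous layer stays within $o(1)$ of a concave unidirectional shear flow of size $V$. Above it, the velocity passes from this fast stream to $U$ through a family of solutions of \eqref{wall}. The transition is spread over so many scales that $|y\p_yu|$ is small, and Hardy's inequality then makes it harmless whatever its shape. What remains is the contraction of the radius by transport. This is proportional to the radius and cannot exhaust it in finite time.

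Several tools come from earlier work. Tangential blowing is a classical engineering remedy for separation, and logarithmic cut-offs combined with Hardy's inequality go back to Hopf \cite{Hopf}. The Rayleigh--Arnold weight for concave layers was used in \cite{GMM1,GMM2}, conormal analytic energy estimates in \cite{WWZ}, the weighted vorticity $y\omega$ in \cite{KVW}, and a radius depending on the solution in \cite{Ch}. The good unknown in Appendix \ref{appA} is a three-dimensional form of those in \cite{AWXY,MW}.

Section 2 builds the approximate solution. Section 3 estimates the remainder and proves both theorems. The appendices contain the solution of the Prandtl equations and the computation of the error terms.

\section{Construction of approximate solution}

Until the proof of Theorem \ref{main}, $u^E$ is analytic and satisfies \eqref{cond}. Set
\[
\ep=\sqrt\nu,\quad Y=y/\ep,\quad \jY=1+|Y|,\quad S_\rho=\{x\in\mathbb C^2/(2\pi\mathbb Z)^2:|\im x_j|<\rho\},\quad [f]_\rho=\sup_{x\in S_\rho}|f|.
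\]
By \eqref{Eu}, $U$, $P$ and their time derivatives are bounded and holomorphic on a fixed strip. We fix a unit vector $e\in\R^2$ with $|k\cdot e|\ge c/|k|$ for $k\in\mathbb Z^2\setminus\{0\}$.

The construction has large parameters $V,L,N,K,1/\ep$, chosen in this order. Constants $C,c$ and the sign $\lesssim$ depend only on $u^E$ and $T$. A subscript allows dependence on that parameter and the preceding ones.

\subsection{Flows along the wall}

\begin{lem}\label{lemwall}
There is $d>0$ such that the following holds for each fixed integer $j_0$ and all large $V$.
\begin{enumerate}[i)]
\item Equation \eqref{wall} has a solution $Q=Ve+q$ on $[0,T]$ with $[\p_t^jq]_d=O(V^{-1})$ for $j\le j_0$.
\item There are solutions $W(t,x,\sigma)$ of \eqref{wall} and $\varrho(t,x,\sigma)$ of $\p_t\varrho+\dv_x(\varrho W)=0$, holomorphic for $x\in S_d$ and for $\sigma$ in a $V$-dependent neighborhood of $[0,1]$, and real for real arguments, such that
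\[
W|_{\sigma=0}=Q,\qquad W|_{\sigma=1}=U,\qquad |\nabla_xW|+|\log\varrho|+|\nabla_x\log\varrho|\le C.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider initial data $\bar w+w(x)$. Here $\bar w\in\R^2$ is arbitrary, and $w$ is real analytic, bounded on a fixed strip, and satisfies
\[
a_1+a_2^2\le1-c,\qquad\text{where } a_1=T\|\nabla_xw\|_{L^\infty(\T^2)},\quad a_2^2=T^2\|\nabla^2_xP\|_{L^\infty}.
\]
Solve $\ddot X=-\nabla_xP(t,X)$ with $X(0)=x$ and $\dot X(0)=\bar w+w(x)$. By Gronwall's inequality, $X-x-t\bar w$ and $\dot X-\bar w$ are bounded and holomorphic on a strip, uniformly in $\bar w$. For real $x$, the linearized equation gives
\[
|\nabla_xX-I|\le\cosh a_2-1+a_1\frac{\sinh a_2}{a_2}\le a_1+a_2^2\le1-c .
\]
So $X(t,\cdot)$ has a holomorphic inverse on a thinner strip, again uniformly. Then $\dot X\circ X^{-1}$ solves \eqref{wall}, and $\varrho=(\det\nabla_xX)^{-1}\circ X^{-1}$ solves the continuity equation. Both obey the bounds in ii).

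For i), define gradient fields $q_j$ by
\[
e\cdot\nabla_xq_1=-\nabla_xP,\qquad e\cdot\nabla_xq_{j+1}=-\p_tq_j-\sum_{0<i<j}q_i\cdot\nabla_xq_{j-i}.
\]
The right sides are gradients, so the Diophantine condition gives solutions with an arbitrarily small loss of radius. The sum $Q_J=Ve+\sum_{j\le J}V^{-j}q_j$ solves \eqref{wall} up to $O(V^{-J})$. Let $Q$ be the exact solution with the same initial value. Comparing characteristics gives $Q-Q_J=O(V^{-J})$. Each time derivative costs at most a factor $V$, so we take $J=j_0+1$.

For ii), take the data $(1-\sigma)Q(0)+\sigma U(0)$. By \eqref{cond} they have the above form when $V$ is large, and the construction depends holomorphically on $\sigma$.
\end{proof}

The integer $j_0$ needed in Appendix \ref{appA} is an absolute constant. We now fix $\rho_0>0$, independent of $V$ and small compared with $d$ and with the radius of analyticity of $u^E$.

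\subsection{The logarithmic layer}

\begin{lem}\label{lemlog}
For $N$ large there is a solution $u^S(t,x,z)$ of
\begin{equation}\label{hyd}
\p_tu^S+u^S\cdot\nabla_xu^S-\Big(\int_0^z\dv_xu^S\Big)\p_zu^S+\nabla_xP=0,
\end{equation}
smooth for $z\ge0$ and holomorphic for $x\in S_{3\rho_0}$, $|\arg z|<3\rho_0$, such that
\[
|\nabla_xu^S|\le C,\qquad|z\p_zu^S|\le\frac{C_V}{\log N},\qquad|u^S-Q|\le C_N|z|^2,\qquad|u^S-U|\le \frac{C_N}{1+|z|^{2}}.
\]
\end{lem}

\begin{proof}
For $|\arg\zeta|<\pi/4$ let
\[
\Sigma(\zeta)=\frac1{2\log N}\log\frac{1+N^2\zeta^2}{1+\zeta^2},\qquad
Z(t,x,\zeta)=\int_0^\zeta\varrho\big(t,x,\Sigma(\zeta')\big)\,d\zeta'=:\zeta\bar\varrho .
\]
Both $|\zeta\Sigma'|$ and the distance from $\Sigma$ to $[0,1]$ are $O(1/\log N)$. Moreover $|\Sigma|\le C_N|\zeta|^2$ and $|1-\Sigma|\le C_N|\zeta|^{-2}$. Since $\bar\varrho=\int_0^1\varrho(\Sigma(\lambda\zeta))\,d\lambda$, we get
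\[
|\bar\varrho-\varrho(\Sigma(\zeta))|+|\zeta\p_\zeta\bar\varrho|\le C_V/\log N,\qquad|\im\log\bar\varrho|\le C\rho_0+C_V/\log N .
\]
Hence the equation $\log\zeta=\log z-\log\bar\varrho$ determines a holomorphic function $\zeta(t,x,z)$ by contraction, and $|\zeta|$ is comparable to $|z|$. Put $u^S=W(t,x,\Sigma(\zeta))$. The stated bounds follow.

To check \eqref{hyd}, note that the continuity equation gives
\[
\p_\zeta(\p_tZ+W\cdot\nabla_xZ)=-\varrho\dv_xW+\p_\zeta W\cdot\nabla_xZ=-\varrho\dv_xu^S .
\]
So the surfaces $z=Z(t,x,\zeta)$ move with the velocity $(u^S,-\int_0^z\dv_xu^S)$. On each of them, \eqref{hyd} reduces to \eqref{wall}.
\end{proof}

\subsection{The viscous layer}

Let $s=1+t$, $\Theta=\operatorname{erf}\big(Y/(2\sqrt s)\big)$ and $\Gamma=\p_Y\Theta=(\pi s)^{-1/2}e^{-Y^2/4s}$. The Prandtl operator is
\[
\cP(u)=\p_tu+u\cdot\nabla_xu-\Big(\int_0^Y\dv_xu\Big)\p_Yu-\p_Y^2u+\nabla_xP .
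\]

\begin{prop}\label{propP}
For large $V$, the equation $\cP(u^P)=0$ has a solution $u^P=Q\Theta+g$ on $[0,T]$, holomorphic in $x\in S_{3\rho_0}$ and smooth at $t=0$. It satisfies $g|_{Y=0}=0$ and, as $V\to\infty$,
\[
\sum_{j=0,1}\big\|e^{Y^2/7s}[\p_Y^jg]_{3\rho_0}\big\|_{L^\infty_tL^2_Y}+\big\|e^{Y^2/7s}[\p_Y^2g]_{3\rho_0}\big\|_{L^2_tL^2_Y}\longrightarrow0 .
\]
\end{prop}

The proof is in Appendix \ref{appA}. As a consequence, the deviation from the concave shear flow is small:
\begin{equation}\label{defa}
a(t,Y):=\big[\p_Y^2(u^P-V\Theta e)\big]_{3\rho_0}\quad\text{satisfies}\quad\|\jY e^{Y^2/8s}a\|_{L^2_tL^2_Y}\to0 .
\end{equation}

\subsection{The approximate solution}

Let $\chi$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
u^B=Q(\Theta-1)+\chi(2Y/L)g,\qquad b=u^S(t,x,Y/K)-U+u^B,\qquad\tilde b=\int_0^Yb,
\]
and
\begin{equation}\label{ua}
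u^a=u^E+u^\ell,\qquad u^\ell=e^{-y}\big(b-\ep\tilde b,\ -\ep\dv_x\tilde b\big).
\end{equation}
The field $u^a$ is divergence free and vanishes on the wall. Its error in \eqref{NS} is
\[
f=\p_tu^a+u^a\cdot\nabla u^a+\nabla p^E-\ep^2\Delta u^a.
\]
Above the height $Y=L$ we use the coordinate $\tau$ defined by
\[
y=\ep L+r,\qquad r=\log(1+e^\tau),\qquad\p_\tau=\phi\,\p_y,\qquad\phi=1-e^{-r}.
\]
Let $\mathcal Y$ be the image of the strip $|\im\tau|<2\rho_0$. On it, $|\arg y|$, $|\arg\phi|$ and $|\im y|$ are at most $|\im\tau|$, and $|\phi|\lesssim\min(1,|y|)$. Both $u^a$ and $f$ are holomorphic in $y\in\mathcal Y$.

Let $\mathfrak f(t)$ be the supremum of $\ep^{-1/2}\|f(t,x,\cdot)\|_{L^2}$, taken over $x\in S_{2\rho_0}$ and over the half-line $\R_+$ and the curves $\im\tau=\mathrm{const}$ in $\mathcal Y$.

\begin{prop}\label{propA}
There are $c_0>0$ and $\eta=\eta(V)\to0$ with the following property. Let $V$ be large and $0<\delta<1$. If $L,N,K,1/\ep$ are successively large enough, then for $x\in S_{2\rho_0}$:
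\begin{enumerate}[i)]
\item $|\nabla_xu^a|+|u^a_3|\le C$ for $y\in\R_+\cup\mathcal Y$, and $|u^a_3|\le\ep\eta Y$ for $0\le Y\le L$;
\item $|y\nabla u^\ell|\le\delta e^{-\re y/2}$ for $y\in\mathcal Y$;
\item $|y\p_yu_h^\ell-e^{-y}Y\p_Yu^B|\le\delta$ for $y\in\R_+$, and $\|\jY[\p_Yu^B]_{2\rho_0}\|_{L^2_Y}\le CV$;
\item on $0<Y<L/2$ we have $\|[\p_Yu^a_h]_{2\rho_0}\|_{L^2_Y}\le CV$ and $|\p_Y^2(u^a_h-V\Theta e)|\le a+a'$, where $a'=a'(t,Y)$ and $\|a'\|_{L^2_Y}\le\delta$;
\item $\|\mathfrak f\|_{L^2(0,T)}\le C_Ve^{-c_0L^2}$.
\end{enumerate}
\end{prop}

This is verified in Appendix \ref{appB}.

\section{Estimates of the remainder and proof of the main theorems}

Take $u_0^\nu=u^a(0)$. The remainder $u=u^\nu-u^a$ solves
\begin{equation}\label{rem}
\p_tu+(u^a+u)\cdot\nabla u+u\cdot\nabla u^a+\nabla p-\ep^2\Delta u=-f,\quad\dv u=0,\quad u|_{y=0}=u|_{t=0}=0 .
\end{equation}
With $\omega=\curl u$ and $\omega^a=\curl u^a$,
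\begin{equation}\label{vort}
\p_t\omega+(u^a+u)\cdot\nabla\omega-\ep^2\Delta\omega=\omega\cdot\nabla(u^a+u)+\omega^a\cdot\nabla u-u\cdot\nabla\omega^a-\curl f .
\end{equation}

Write $v=u_3/\ep$ and $v_L=v|_{Y=L}$. Integrating $\p_y(e^ru_3)=e^r(u_3-\dv_xu_h)$ gives, for $Y>L$,
\begin{equation}\label{split}
u_3\p_y=v_Le^{-r}\p_Y+w\,\p_\tau,\qquad w(\tau)=\int_0^\infty e^{-\lambda}(u_3-\dv_xu_h)(\tau-\lambda)\,d\lambda .
\end{equation}
The same formula for $u^a$ defines $v_L^a$ and $w^a$. By Proposition \ref{propA}, $|v_L^a|\le\eta L$, while $w^a$, $\nabla_xu^a$ and $\p_\tau u^a$ are bounded by $C$. So there is $K_0$, \emph{independent of all the parameters}, such that
\begin{equation}\label{K0}
|\im u_h^a|+|\im w^a|\le K_0\rho\qquad\text{for }x\in S_\rho,\ |\im\tau|\le\rho\le\rho_0 .
\end{equation}
The bound on $\im u^a_h$ holds for all real $y$ as well. Put $\rho_*=\frac12\rho_0e^{-K_0T}$. In this section $\rho\in[\rho_*,\rho_0]$.

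\subsection{Analytic norms and preliminaries}

For $F$ holomorphic on $S_\rho$, let
\[
|F|_j^2=\sum_{|\alpha|\le j}\int_{S_\rho}|\p_x^\alpha F|^2,\qquad|F|_{j,+}^2=\sum_{|\alpha|\le j}\int_{\p S_\rho}|\p_x^\alpha F|^2,
\]
and let $\langle\cdot,\cdot\rangle_j$ be the scalar product of the first norm. Both norms are diagonal in Fourier series, and
\[
\p_\rho|F|_j^2=|F|_{j,+}^2,\qquad|F|_j\lesssim|F|_{j,+},\qquad[F]_\rho\lesssim|F|_3 .
\]
Holomorphic derivatives annihilate $\bar F$ and $\bar G$. The divergence theorem on $S_\rho$ therefore gives, for holomorphic $F$, $G$ and a holomorphic vector field $h$,
\begin{gather}
|\langle\p_iF,G\rangle_0|\le|F|_{0,+}|G|_{0,+},\label{loss}\\
|2\re\langle h\cdot\nabla_xF,F\rangle_0|\le[\im h]_\rho|F|_{0,+}^2+2[\dv_xh]_\rho|F|_0^2 .\label{transp}
\end{gather}
For $j=7,8$ it follows that
\begin{equation}\label{prod}
|\langle AB,F\rangle_j|\lesssim[A]_\rho|B|_{j-1,+}|F|_{j,+}+|A|_j|B|_{j-1}|F|_j .
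\end{equation}
Indeed, \eqref{loss} treats the term in which $j$ derivatives fall on $B$. In every other term, one factor is bounded by Sobolev embedding.

For functions of $(x,Y)$, we denote by $\|F\|_j$ and $\|F\|_{j,+}$ the $L^2(dY)$ norms of $|F|_j$ and $|F|_{j,+}$.

For the outer region we define $\tn F_j$, $\tn F_{j,+}$ and $\langle\!\langle\cdot,\cdot\rangle\!\rangle_j$ in the same way on the domain $S_\rho\times\{|\im\tau|<\rho\}$. Here we use derivatives in $(x,\tau)$ and the weight $\ep^{-1}\phi(\re\tau)$. This weight has a bounded logarithmic derivative, so \eqref{loss} and \eqref{transp} persist up to terms of order zero.

Let $|A|_\infty$ be the supremum on this domain of the derivatives of $A$ of order at most $4$. The argument for \eqref{prod} gives
\begin{align}
|\langle\!\langle AB,F\rangle\!\rangle_8|&\lesssim\big(|A|_\infty\tn B_{7,+}+|B|_\infty\tn A_{7,+}\big)\tn F_{8,+},\label{prod2}\\
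|\langle\!\langle AB,F\rangle\!\rangle_8|&\lesssim\tn A_8|B|_{7,+}\tn F_{8,+}\qquad\text{if }B=B(x).\label{prod3}
\end{align}
If $|A|\le\delta$ on $S_{2\rho_0}\times\mathcal Y$, then Cauchy's estimates bound the left side by $C\delta\tn B_{7,+}\tn F_{8,+}$. Since $\phi(\tau)\le e^\lambda\phi(\tau-\lambda)$, the convolution in \eqref{split} is bounded in all these norms.

\begin{lem}\label{lemout}
Let $\Xi=\phi\,\omega$. Then
\begin{gather}
\tn u_8+\tn{\phi\nabla u}_8\lesssim\tn\Xi_8+\|u\|_8,\quad\text{and likewise for the norms with }+,\label{ell}\\
\re\langle\!\langle\ep^2\phi\Delta\omega,\Xi\rangle\!\rangle_8\le-c\big(\tn{\ep\nabla\Xi}_8^2+\tn{\ep\omega}_8^2\big)+C\|\ep\nabla u\|_8^2 .\label{visc}
\end{gather}
For any $F$ we also have $\|\mathbf 1_{Y>L}F\|_j\lesssim\tn F_j$ and $\sup|F|^2\lesssim\tn F_3\tn{\p_YF}_3$.
\end{lem}

\begin{proof}
Fix a Fourier mode in $x$, and let $\|\cdot\|_{(\vartheta)}$ be the weighted $L^2$ norm on the curve $\im\tau=\vartheta$. For a vector field $F$, the product $\phi F$ vanishes at the endpoint of this curve. If $\p_y$ is replaced by the arclength derivative, then
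\[
\|\nabla(\phi F)\|^2=\|\curl(\phi F)\|^2+\|\dv(\phi F)\|^2 .
\]
The two derivatives differ by a factor $1+O(\rho_0)$. Hence
\[
\|\phi\nabla F\|_{(\vartheta)}\lesssim\|\phi\curl F\|_{(\vartheta)}+\|\phi\dv F\|_{(\vartheta)}+\|F\|_{(\vartheta)} .
\]
Take $F=u$. Since $\p_\vartheta u=i\phi\p_yu$, Gronwall's inequality gives
\[
\|u\|_{(\vartheta)}\lesssim\|u\|_{(0)}+\Big|\int_0^\vartheta\|\Xi\|_{(\vartheta')}\,d\vartheta'\Big|.
\]
Next take $F=\p_\tau^iu$ successively. The commutators involve only $\p_\tau^{i'}(\phi\nabla u)$ with $i'<i$. Summing over the modes proves \eqref{ell}.

Plancherel's theorem in $\re\tau$, applied to $\phi^{1/2}F$, proves the bound on the real line. Separating low and high frequencies, it also gives
\begin{equation}\label{interp}
\tn\omega_8\le\iota\tn{\p_\tau\omega}_8+C(\iota)\|\omega\|_8\qquad\text{for every }\iota>0 .
\end{equation}
Now $\phi\p_y^2\omega=\phi^{-2}(\p_\tau^2\Xi+c_1\p_\tau\Xi+c_2\Xi)$ with bounded holomorphic $c_1,c_2$, and $\re\phi^{-2}\ge c|\phi|^{-2}$. After an integration by parts in $\re\tau$, the left side of \eqref{visc} is at most $-c\tn{\ep\nabla\Xi}_8^2+C\tn{\ep\omega}_8^2$. Since $\p_y\Xi=\p_\tau\omega+e^{-r}\omega$, \eqref{interp} gives \eqref{visc}.

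The last claim follows from $|F|^2\le2\int|F||\p_YF||dY|$ on each curve, and Sobolev embedding in the five real variables $(x,\im\tau)$.
\end{proof}

\subsection{Key functional}

By \eqref{defa} and dominated convergence, we can choose $Y_0=Y_0(V)\le V^{-8}$ so that
\[
n_V(t):=V^{-1}+\|\jY e^{Y^2/8s}a\|_{L^2_Y}+V^2\|a\|_{L^2(0,\sqrt{Y_0})}
\]
tends to zero in $L^2(0,T)$ as $V\to\infty$. Take $\chi_0\in C_c^\infty(0,\infty)$ with $0\le\chi_0\le1$, $\chi_0=1$ on $[Y_0,2/Y_0]$, and $|Y\chi_0'|\le V^{-6}$. We take $L$ so large that its support lies in $(0,L/2)$. Define
\[
\mu=\frac{\chi_0}{|\p_Y^2\Theta|^{1/2}},\qquad\varpi=\ep\omega_h=(\p_Yu_h-\ep\nabla_xu_3)^\perp,\qquad R=-\curl_x\varpi=(\p_Y^2+\ep^2\Delta_x)v,
\]
where $(h_1,h_2)^\perp=(-h_2,h_1)$. The energy and the dissipation are
\begin{align*}
E&=\|u\|_8^2+\kappa\tn\Xi_8^2+V^4\big(\|\mu\varpi\|_7^2+\|\mu R\|_7^2\big),\\
D&=\|\ep\nabla u\|_8^2+\kappa\big(\tn{\ep\nabla\Xi}_8^2+\tn{\ep\omega}_8^2\big)+V^4\big(\|\mu\ep\nabla\varpi\|_7^2+\|\mu\ep\nabla R\|_7^2\big)+E .
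\end{align*}
The constant $\kappa>0$ is fixed so that $2\kappa C\le1$ for the constant $C$ in \eqref{visc}. Let $E_+$ denote $E$ formed with the boundary norms.

The next lemma shows that the normal velocity in the viscous layer is much smaller than $E_+^{1/2}$. This compensates for the large shear.

\begin{lem}\label{lemv}
We have $|v|_{7,+}\lesssim Y^{1/2}\|u\|_{8,+}$ and $|v|_{7}\lesssim Y^{1/2}\|u\|_{8}$. Moreover
\begin{equation}\label{vb}
|v|_{7,+}\lesssim\big(V^{-2}Y+Y_0^{1/2}\big)E_+^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The first two bounds follow from $\p_Yv=-\dv_xu_h$. For the mode $k$, put $\alpha=\ep|k|$ and $h=\p_Y\hat v+\alpha\hat v$. Then
\[
\|h\|_{L^2}\lesssim|k|\|\hat u\|_{L^2},\qquad \p_Yh-\alpha h=\hat R,\qquad |\hat v(Y)|\le\int_0^Y|h|.
\]
Choose $Y_*\in[1/Y_0,2/Y_0]$ with $|h(Y_*)|\le Y_0^{1/2}\|h\|_{L^2}$. Since $\p_Y^2\Theta$ is integrable, for $Y_0\le Y\le1/Y_0$ we have
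\[
|h(Y)|\le|h(Y_*)|+\int_Y^{Y_*}|\hat R|\lesssim Y_0^{1/2}\|h\|_{L^2}+\|\mu\hat R\|_{L^2}.
\]
Thus $|\hat v|\lesssim Y\|\mu\hat R\|_{L^2}+Y_0^{1/2}\jY\|h\|_{L^2}$. For $Y>1/Y_0$ the same bound follows from $|\hat v|\le Y^{1/2}\|h\|_{L^2}$. Summing over $k$ gives \eqref{vb}.
\end{proof}

\subsection{Energy estimates}

\begin{prop}\label{propE}
Let $\rho=\rho(t)$ be absolutely continuous, and put $n=Cn_V+C_V\delta+C_VLD^{1/2}$. Then
\begin{equation}\label{EE}
\frac{dE}{dt}+cD\le(\rho'+K_0\rho+n)E_++\big(C_V(1+n_V)+C\eta^2L^2\big)E+C_VE^{1/2}D+C_V\mathfrak f^2 .
\end{equation}
\end{prop}

\begin{proof}
The motion of the domain contributes $\rho'E_+$. By \eqref{transp} and \eqref{K0}, the transport operators $u_h^a\cdot\nabla_x$ in all parts of $E$, together with $w^a\p_\tau$ in the outer part, contribute at most $K_0\rho E_++CE$. Only derivatives of $u^a_h$ enter the commutators, so the size $V$ of $u_h^a$ plays no role here.

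We call a term \emph{harmless} if it is bounded by
\[
(C_V+C\eta L)D^{1/2}E^{1/2}+C_V(1+n_V)E+C_V\mathfrak fD^{1/2}.
\]
By Young's inequality, such terms are consistent with \eqref{EE}.

Since $\p_Yu$ is a combination of $\ep\omega$ and $\ep\nabla_xu$, Lemma \ref{lemout} gives
\begin{equation}\label{sup}
\sup_Y|u|_8+\big|(u,\ \Xi,\ w,\ \nabla_{x,\tau}u,\ \nabla_{x,\tau}\Xi)\big|_\infty\lesssim D^{1/2}.
\end{equation}

\smallskip
\noindent(1) \textbf{Estimate for $u$.} Pair \eqref{rem} with $u$ in the norm $\|\cdot\|_8$. On each torus $\im x=\mathrm{const}$ the pressure drops out, and the viscous term gives $\|\ep\nabla u\|_8^2$.

By Proposition \ref{propA} i), \eqref{split} and Lemma \ref{lemout},
\[
\|u_3^a\p_yu\|_8\lesssim\eta LD^{1/2}+E^{1/2}.
\]
So this term is harmless. So are $f$ and all of $u\cdot\nabla u^a$ except $u_3\p_yu_h^\ell$. For the latter, use Proposition \ref{propA} iii) and \eqref{prod}. Up to harmless terms, it contributes
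\[
C\Big(\delta\|u_3/y\|_{7,+}+V\sup_Y\jY^{-1}|v|_{7,+}\Big)\|u\|_{8,+}\lesssim(\delta+V^{-1})E_+ ,
\]
by Hardy's inequality and \eqref{vb}.

The nonlinear terms are $u_h\cdot\nabla_xu$, the term $v\p_Yu$ for $Y<L$, and $v_Le^{-r}\p_Yu+w\p_\tau u$ for $Y>L$. Apply \eqref{prod} with $B=\nabla_xu$, $v$, $v_L$ and $w$ respectively. By Lemma \ref{lemv}, \eqref{sup} and $\|\mathbf 1_{Y>L}\p_\tau u\|_8\lesssim E^{1/2}$, they contribute at most $CLD^{1/2}E_+$.

\smallskip
\noindent(2) \textbf{Estimate for $\Xi$.} Multiply \eqref{vort} by $\phi$ and pair with $\Xi$. The viscous term is given by \eqref{visc}. Its positive part is absorbed by step (1), by the choice of $\kappa$. By \eqref{split},
\[
\phi\,u^a\cdot\nabla\omega=u^a_h\cdot\nabla_x\Xi+w^a\p_\tau\Xi-w^ae^{-r}\Xi+v_L^ae^{-r}\phi\p_Y\omega .
\]
The last two terms are harmless, because $\tn{\phi\p_Y\omega}_8\lesssim D^{1/2}$. By \eqref{ell} and Cauchy's estimates, the terms on the right of \eqref{vort} that contain $u^E$ or $f$ are harmless too.

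With $\omega^\ell=\curl u^\ell$, the other linear terms are
\begin{multline*}
\big[\Xi_h\cdot\nabla_xu^\ell+\omega_3^\ell\p_\tau u-u_h\cdot\nabla_x(\phi\omega^\ell)\big]\\
+\big[(\curl_xu_h)\p_\tau u^\ell+\phi\omega_h^\ell\cdot\nabla_xu-w\,\phi\p_\tau\omega^\ell\big]-\ep v_Le^{-r}\p_\tau\omega^\ell .
\end{multline*}
The first bracket is harmless. The coefficients in the second are $O(\delta)$ by Proposition \ref{propA} ii), so it contributes $C\delta E_+$. The same bound gives $\tn{\ep e^{-r}\p_\tau\omega^\ell}_8\lesssim\delta L^{-1/2}$, while $|v_L|_{7,+}\lesssim L^{1/2}E_+^{1/2}$. By \eqref{prod3}, the last term also contributes $C\delta E_+$.

The nonlinear terms are
\[
u_h\cdot\nabla_x\Xi,\qquad w(\p_\tau\Xi-e^{-r}\Xi),\qquad\Xi_h\cdot\nabla_xu,\qquad(\curl_xu_h)\p_\tau u,\qquad v_Le^{-r}\phi\p_Y\omega .
\]
Use \eqref{prod2}, \eqref{ell} and \eqref{sup} for the first four, and \eqref{prod3} for the last. The total is at most $CLD^{1/2}E_+$.

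\smallskip
\noindent(3) \textbf{Estimate for $\varpi$ and $R$.} We work on the support of $\mu$, which depends only on $V$. Put $A=\p_Yu^a_h$ and $\mathcal D^a=\p_t+u^a\cdot\nabla-\ep^2\Delta$. The horizontal part of \eqref{vort} reads
\begin{equation}\label{varpi}
\mathcal D^a\varpi=\big[A^\perp\cdot\nabla_xu_h+(\curl_xu_h)A\big]-v\,\p_YA^\perp+J-\mathcal Q-(\p_Yf_h-\ep\nabla_xf_3)^\perp,
\end{equation}
where
\begin{align*}
J&=\varpi\cdot\nabla_xu^a_h+\omega^a_3\p_Yu_h-\ep u_h\cdot\nabla_x\omega^a_h-\ep\nabla_x^\perp u^a_3\cdot\nabla_xu_h+u_3\p_Y\nabla_x^\perp u^a_3,\\
\mathcal Q&=u_h\cdot\nabla_x\varpi+v\p_Y\varpi-\varpi\cdot\nabla_xu_h-(\curl_xu_h)\p_Yu_h .
\end{align*}
Here $\|\mu J\|_8\le C_VD^{1/2}$.

We pair \eqref{varpi} with $V^4\mu^2\varpi$, and its image under $-\curl_x$ with $V^4\mu^2R$, both at order $7$. Since $|\chi_0'|^2\le C_V\chi_0$, we have $|\p_t\mu^2|+|\p_Y^2\mu^2|\le C_V\mu$. Also $\|\varpi\|_8+\|R\|_7\lesssim D^{1/2}$. So the commutators with the weight are harmless. The force is harmless after one integration by parts. The normal transport and the commutator of $\curl_x$ with $u^a\cdot\nabla$ are harmless as well, since $D$ controls $\|\mu\p_YR\|_7$, $\|\mu\p_Y\varpi\|_7$ and $\|\varpi\|_8$.

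In the estimate for $\varpi$, the remaining linear terms involve at most eight derivatives of $u$, and are harmless.

In the estimate for $R$, the second derivatives of $u_h$ cancel in the curl of the bracket. Indeed, with $A$ frozen,
\[
\curl_x\big((\curl_xu_h)A\big)=-A^\perp\cdot\nabla_x\curl_xu_h .
\]
So the only linear source in the equation for $R$ that is not harmless is
\[
\p_YA\cdot\nabla_xv=V\p_Y^2\Theta\;e\cdot\nabla_xv+(\p_YA-V\p_Y^2\Theta\,e)\cdot\nabla_xv .
\]

For the first part, $\mu^2\p_Y^2\Theta=-\chi_0^2$. On the mode $k$, integration by parts and Hardy's inequality give
\[
\Big|\re\int\chi_0^2\,i(k\cdot e)\hat v\,\overline{\hat R}\,dY\Big|=\Big|\re\int(\chi_0^2)'\,i(k\cdot e)\hat v\,\overline{\p_Y\hat v}\,dY\Big|\le4V^{-6}|k|\,\|\p_Y\hat v\|_{L^2}^2 .
\]
By \eqref{loss}, applied to each mode, the contribution is at most $CV^{4+1-6}\|u\|_{8,+}^2\le CV^{-1}E_+$.

By \eqref{prod} and Proposition \ref{propA} iv), the second part contributes a harmless term plus
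\[
CV^2\big\|\mu(a+a')|v|_{7,+}\big\|_{L^2_Y}E_+^{1/2}.
\]
We have $\mu\lesssim Y^{-1/2}e^{Y^2/8s}$. Lemma \ref{lemv} therefore gives
\[
\mu|v|_{7,+}\lesssim E_+^{1/2}\quad\text{for }Y\le\sqrt{Y_0},\qquad\mu|v|_{7,+}\lesssim V^{-2}\jY e^{Y^2/8s}E_+^{1/2}\quad\text{for }Y\ge\sqrt{Y_0}.
\]
So this contribution is at most $(Cn_V+C_V\delta)E_+$.

It remains to treat $\mathcal Q$ and $\curl_x\mathcal Q$. The terms that lose a derivative have the forms
\[
u_h\cdot\nabla_xR,\qquad\p_Y\varpi\,\nabla_xv,\qquad\varpi\,\nabla_x^2u_h,\qquad\p_Yu_h\,\nabla_x^2u_h .
\]
Both $\sup(|\mu\varpi|+|\mu\p_Yu_h|)$ and $\|\mu\p_Y\varpi\|_7$ are at most $C_VD^{1/2}$. By \eqref{prod}, these terms contribute at most $C_V(D^{1/2}E_++E^{1/2}D)$. All other terms, including $v\p_YR$, are bounded by $C_VD$ in the norm $\|\mu\cdot\|_7$.

Adding the three estimates proves \eqref{EE}.
\end{proof}

\subsection{Proof of the main theorems}

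\begin{proof}[Proof of Theorem \ref{ana}]
For fixed $\ep$ and $\rho$, the equation \eqref{rem} is locally solvable from any datum with $E<\infty$, with $E$ continuous and $D$ integrable. To see this, note first that the Stokes evolution preserves holomorphy in $x$, being diagonal in Fourier series. It also preserves holomorphy in $\tau$. Indeed, each mode of the vorticity satisfies a heat equation, which can be solved on the curves $\tau\in\tau_0+\R$ with its Dirichlet data at $Y=L$. The result is holomorphic in $\tau_0$ and is the original solution for real $\tau_0$. The velocity is then recovered from an ordinary differential equation. Finally, $E_+\le C_\ep E^{1/2}D^{1/2}$. So the bilinear estimates above make Picard's iteration contract for short times in the norm $(\int D)^{1/2}+(\int E_+^2)^{1/4}$.

We now fix the parameters, using the constants of \eqref{EE}. Choose $V$ so that
\[
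C\int_0^Tn_V\,dt\le\rho_*/4,\qquad C\eta^2T\le c_0 .
\]
Then choose $\delta$ with $C_V\delta T\le\rho_*/4$. Define the radius, together with the solution, by $\rho'=-K_0\rho-n$ and $\rho(0)=\rho_0$.

As long as $\rho\ge\rho_*$ and $C_VE^{1/2}\le c/2$, Gronwall's inequality and Proposition \ref{propA} v) give
\begin{equation}\label{final}
E(t)+\int_0^tD\le C_Ve^{C\eta^2L^2T}e^{-2c_0L^2}\le C_Ve^{-c_0L^2}.
\end{equation}
For $L$ large, this improves the bound on $E$ and gives $\int_0^tn\le3\rho_*/4$. Consequently
\[
\rho(t)\ge\rho_0e^{-K_0T}-\int_0^tn\ge\tfrac54\rho_*.
\]
Fix such an $L$, and then $N$ and $K$ as in Proposition \ref{propA}. By continuation, the solution exists on $[0,T]$ and satisfies \eqref{final} for all small $\ep$.

We have $\|u\|_{L^\infty(\Omega)}^4\lesssim ED$, and $u^\ell-(b,0)\to0$ uniformly. This proves the second estimate of the theorem if $L$ is large. It also places $u^\nu$ in the Serrin class $L^4_tL^\infty$, so $u^\nu$ is strong and is unique among Leray--Hopf solutions. The bound $\mathcal I(\nu)=O(\ep)$ follows from \eqref{ua}, \eqref{final} and $dy=\ep\,dY$. Finally, $u^\ell(0)$ is bounded and tends to zero in $L^2(\Omega)$ and in $H^3(\{y>d\})$ for every $d>0$.
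\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use two classical facts about \eqref{Eu}.
\begin{enumerate}[(a)]
\item The data whose solution belongs to $C([0,T];H^3)$ form an open subset of $H^3$, on which the solution depends continuously on the data \cite{KL,BV}.
\item A solution in $C([0,T];H^3)$ with analytic data is analytic on $[0,T]$ \cite{BB,KV}.
\end{enumerate}
These are stated in the references for bounded domains or for $\R^3_+$, and the proofs apply equally with periodic $x$.

Analytic divergence free fields tangent to the wall are dense among such fields in $H^3$. For instance, one may use trigonometric polynomials in $x$ whose coefficients are polynomials in $y$ times $e^{-y}$. So there are analytic solutions $u^{E,j}\to u^E$ in $C([0,T];H^3)$. Their pressure gradients converge in $H^3\subset C^1$, so they satisfy \eqref{cond} for large $j$.

Apply Theorem \ref{ana} to each $u^{E,j}$. Choose $\nu_j\downarrow0$ so that for $\nu\le\nu_j$ both the corresponding $\mathcal I(\nu)$ and the $H^3(\{y>1/j\})$ norm of the initial layer are at most $1/j$. For $\nu_{j+1}<\nu\le\nu_j$, use the data associated with $u^{E,j}$.
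\end{proof}

\appendix

\section{Proof of Proposition \ref{propP}}\label{appA}

In this appendix $\nabla$ and $\dv$ act in $x$. The subscripts $1,2$ denote components along $e$ and $e^\perp$, so that $\p_1=e\cdot\nabla$ and $\p_2=e^\perp\cdot\nabla$. We put $l=\log V$, and $o(1)$ refers to $V\to\infty$. Let $m$ be a large absolute constant, fixed in Step 3. A direct computation gives
\[
\cP(Q\Theta+\Gamma\gamma)=\Gamma\big(F^0+\mathcal L\gamma+\mathcal N(\gamma)\big),
\]
where
\begin{align*}
F^0&=\frac{\Theta-1}\Gamma\p_tq+\frac{\Theta^2-1}\Gamma Q\cdot\nabla q-Q\dv q\int_0^Y\Theta,\\
\mathcal L\gamma&=V\Theta\p_1\gamma-Ve\int_0^Y\Gamma\dv\gamma-\p_Y^2\gamma,\\
\mathcal N(\gamma)&=\p_t\gamma+\frac Ys\p_Y\gamma+\Theta(q\cdot\nabla\gamma+\gamma\cdot\nabla q)+\Gamma\gamma\cdot\nabla\gamma-q\int_0^Y\Gamma\dv\gamma\\
&\quad-\Big(\int_0^Y\dv(\Theta q+\Gamma\gamma)\Big)\Big(\p_Y-\frac Y{2s}\Big)\gamma .
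\end{align*}
We have $F^0=O(\jY)$, and the mean of $F^0$ in $x$ is $O(\jY/V)$.

\smallskip
\noindent\textbf{Step 1. An approximate solution on $0<Y<2l$.}
We first solve $\mathcal L\gamma=F$ with $\gamma|_{Y=0}=0$, for a mode $0<|k|\le l^2$. We claim that this can be done with
\begin{equation}\label{res}
\|\gamma\|_{H^2(0,2l)}\lesssim l^CV^{-1/6}\|F\|_{H^1(0,2l)} .
\end{equation}
Let $\lambda=Vk\cdot e$, so that $|\lambda|\gtrsim V/l^2$. The form of $\mathcal A=i\lambda\Theta-\p_Y^2$ is coercive for the norm $\|h\|_\lambda^2=\|h'\|_{L^2}^2+|\lambda|\|\Theta^{1/2}h\|_{L^2}^2$. Splitting the interval at $Y=|\lambda|^{-1/3}$ shows that
\[
|\lambda|^{1/3}\|h\|_{L^2}+|\lambda|^{1/6}|h(0)|+l^{-1/2}|\lambda|^{1/2}\|h\|_{L^1}\lesssim\|h\|_\lambda .
\]

Solve $\mathcal A\gamma_2=F_2$ with $\gamma_2(0)=\gamma_2'(2l)=0$. Then $\|\gamma_2\|_{L^2}\lesssim l^{1/2}|\lambda|^{-5/6}\|F\|_{L^\infty}$. The derivative $h=\gamma_2'$ satisfies $\mathcal Ah=F_2'-i\lambda\Gamma\gamma_2$ and $h'(0)=-F_2(0)$. Hence $\|h\|_\lambda\lesssim l^{1/2}|\lambda|^{-1/6}\|F\|_{H^1}$.

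Next, for $h=\p_Y(k\cdot\gamma)$, the equation $k\cdot(\mathcal L\gamma-F)=0$ is equivalent to
\[
\mathcal Ah=k\cdot F',\qquad h'(0)=-k\cdot F(0).
\]
We solve it with $h(2l)=0$, and get $\|h\|_\lambda\lesssim|k||\lambda|^{-1/6}\|F\|_{H^1}$. As $|k\cdot e|\gtrsim l^{-2}$, the functions $\gamma_2$ and $k\cdot\gamma$ determine $\gamma$, and \eqref{res} follows. Time derivatives obey the same estimate, because $|\p_t^j\Theta|\lesssim\Theta$.

For $k=0$ we invert $\p_t+(Y/s)\p_Y-\p_Y^2$ instead. We use Dirichlet conditions, extend the source to $t\ge-1/2$ so that it vanishes near $t=-1/2$, and start from zero there. The energy method bounds the solution in $C^j_tH^2$ by $l^C$ times the $C_t^{j+1}L^2$ norm of the source.

Starting from $\gamma=0$, we repeatedly remove the modes $|k|\le l^2$ of the residual $F^0+\mathcal L\gamma+\mathcal N(\gamma)$ with these inverses. Each step uses two time derivatives and an arbitrarily small fixed part of the radius. The discarded modes are $O(e^{-cl^2})$.

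The first step gives $\gamma=O(V^{-1/7})$ in $H^2$. The map $\mathcal N:H^2\to H^1$ has Lipschitz constant $O(l^C)$, so by \eqref{res} a correction of the nonzero modes gains a factor $V^{-1/7}$ in the residual. A correction of the mean gains $V^{-1/8}$, since each term it creates has a factor $q$ or $\gamma$. After $8m$ steps we have, for $x\in S_{6\rho_0}$,
\[
\|(\gamma,\p_t\gamma)\|_{H^2}\lesssim V^{-1/7},\qquad\|F^0+\mathcal L\gamma+\mathcal N(\gamma)\|_{H^1}\lesssim V^{-m}.
\]
These bounds imply $\|\gamma\|_{H^3}\lesssim V^2$.

\smallskip
\noindent\textbf{Step 2. Cut-off.}
Write $\chi=\chi(Y/l)$ and set $u^0=Q\Theta+\chi\Gamma\gamma$, $\mathfrak r=\cP(u^0)$ and $\Lambda=\p_Yu^0$. Then
\begin{multline*}
\mathfrak r/\Gamma=\chi\big(F^0+\mathcal L\gamma+\mathcal N(\gamma)\big)+(1-\chi)F^0+\big\{\mathcal N(\chi\gamma)-\chi\mathcal N(\gamma)-[\p_Y^2,\chi]\gamma\big\}\\
+Ve\Big\{\chi\int_0^Y\Gamma\dv\gamma-\int_0^Y\chi\Gamma\dv\gamma\Big\}.
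\end{multline*}
All terms except the first vanish for $Y<l$. The braces are $O(V^{-1/8})$ in $H^1(0,2l)$ and are constant in $Y$ beyond $2l$. Also $F^0_2=O(\jY^{-1}+V^{-2}Y)$. Therefore
\begin{equation}\label{rr}
\|e^{Y^2/6s}\mathfrak r\|_{L^2}\lesssim V^{-m},\qquad\frac{|\p_Y\mathfrak r_1|}{V\Gamma}+\frac{|\p_Y\mathfrak r_2|}\Gamma\le o(1)\jY^2+o_{L^2}(1).
\end{equation}
Moreover $\Lambda=\Gamma(Q+\varkappa)$, with $\|\varkappa\|_{H^1}=o(1)$ and $\|\varkappa\|_{H^2}\lesssim V^3$.

\smallskip
\noindent\textbf{Step 3. The exact solution.}
We look for $u^P=u^0+u$ with $u|_{t=0}=0$, in the form
\[
u=\xi\Lambda+\tilde ue^\perp,\qquad\xi=\int_0^YG .
\]
Let $v=-\int_0^Y\dv u$ and $\mathcal D=\p_t+u^0\cdot\nabla-(\int_0^Y\dv u^0)\p_Y-\p_Y^2$. Differentiating $\cP(u^0)=\mathfrak r$ in $Y$ gives $\mathcal D\Lambda+\Lambda\cdot\nabla u^0-\Lambda\dv u^0=\p_Y\mathfrak r$. So $\cP(u^P)=0$ becomes
\begin{gather*}
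\Lambda(\mathcal D\xi+\xi\dv u^0+v)+e^\perp\mathcal D\tilde u=F,\\
F:=2G\p_Y\Lambda-\tilde u\p_2u^0-\xi\p_Y\mathfrak r-\mathfrak r-u\cdot\nabla u-v\p_Yu .
\end{gather*}
Since $\p_Yv=-\dv(\xi\Lambda)-\p_2\tilde u$, this is equivalent to
\begin{equation}\label{GG}
\mathcal DG=\p_2\tilde u+\p_Y\frac{F_1}{\Lambda_1},\qquad\mathcal D\tilde u=F_2-\frac{\Lambda_2}{\Lambda_1}F_1,\qquad\Big(\p_YG+\frac{F_1}{\Lambda_1},\ \tilde u\Big)\Big|_{Y=0}=0 .
\end{equation}
The large term $v\Lambda$ has disappeared.

We use the norms of Section 3 with $\rho\in[4\rho_0,5\rho_0]$. For a small constant $\varsigma>0$, put
\[
H=\big(\varsigma e^{-Y^2/12s}G,\ e^{Y^2/6s}\tilde u\big),\quad\mathcal E=\|H\|_8^2,\quad\mathcal E_+=\|H\|_{8,+}^2,\quad\mathcal F=\|\p_YH\|_8^2+\|\jY H\|_8^2 .
\]
Schur's test gives, for $j=0,1$,
\begin{equation}\label{schur}
\|\jY^{j+1}e^{-Y^2/12s}\xi\|_{L^2}+\|\jY^je^{-Y^2/12s}\xi\|_{L^\infty}\lesssim\|\jY^je^{-Y^2/12s}G\|_{L^2}.
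\end{equation}

Note that $2\p_Y\Lambda_1/\Lambda_1=-Y/s+o_{L^2}(1)$. So the principal operators in \eqref{GG} are $\p_t-\p_Y^2+\p_Y(\frac Ys\,\cdot)$ and $\p_t-\p_Y^2$. With our weights, each has the dissipation $\|\p_YH\|^2+\frac1{18s^2}\|YH\|^2$, up to $C\mathcal E$. Indeed,
\[
\tfrac1{12}+\tfrac1{36}-\tfrac16=-\tfrac16+\tfrac19=-\tfrac1{18}.
\]
The operator $V\Theta\p_1$ is skew-adjoint. By \eqref{loss}, $\p_2\tilde u$ contributes $C\varsigma\mathcal E_+$.

In the other linear terms we integrate $\p_Y(F_1/\Lambda_1)$ by parts. The boundary terms cancel by \eqref{GG}. We use \eqref{rr}, \eqref{schur} and
\[
u^0-V\Theta e=o(1),\qquad\frac{\Lambda_2}{\Lambda_1}=o(V^{-1}),\qquad\p_Y\Lambda_2-\frac{\Lambda_2}{\Lambda_1}\p_Y\Lambda_1=\Gamma\,o_{L^2}(1).
\]
For fixed $\varsigma$, these terms contribute $o(1)(\mathcal F+\mathcal E_+)+CV^{-m}\mathcal F^{1/2}$.

The quadratic terms vanish at $Y=0$ and are not integrated by parts. They are $u\cdot\nabla u+v\p_Yu$ and
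\[
\p_Y\big(u\cdot\nabla\xi+vG+\xi u\cdot\nabla\log\Lambda_1+\xi v\,\p_Y\log\Lambda_1\big).
\]
After expansion, each product contains at most one of the factors $\nabla G$, $\nabla u$, $\nabla\xi$, $v$. We take it as $B$ in \eqref{prod}. With the weights included, \eqref{schur} bounds $|B|_{7,+}$ by $CV\mathcal E_+^{1/2}$, in $L^2_Y$ for the first two factors and in $L^\infty_Y$ for the last two. The other factor is bounded at order $8$ by a fixed power of $V$ times $\mathcal F^{1/2}$, in $L_Y^\infty$ or $L_Y^2$ respectively. Products without such a factor lose no derivative.

Altogether, for an absolute constant $m_0$,
\[
\mathcal E'+c\mathcal F\le\big(\rho'+C\varsigma+o(1)+V^{m_0}\mathcal F^{1/2}\big)\mathcal E_++C\mathcal E+CV^{-2m}.
\]
Take $C\varsigma T\le\rho_0/2$ and $m=m_0+5$. Define $\rho$ by $\rho(0)=5\rho_0$ and the vanishing of the bracket. For large $V$ we obtain $\mathcal E+\int_0^T\mathcal F\lesssim V^{-2m}$ and $\rho\ge4\rho_0$ on $[0,T]$. These estimates hold for the Fourier truncations of \eqref{GG} in $x$, which are semilinear parabolic systems in $Y$. Compactness then gives a solution.

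Finally, for $x\in S_{7\rho_0/2}$, the function $e^{Y^2/7s}u$ solves the heat equation with zero initial and Dirichlet data and a source of size $O(V^{3-m})$ in $L^2_{t,Y}$. So it is $o(1)$ in $L^\infty_tH^1\cap L^2_tH^2$. The proposition follows with $g=\chi\Gamma\gamma+u$. \qed

\section{Proof of Proposition \ref{propA}}\label{appB}

We write $O_K(\cdot)$ for bounds that may depend on $V,L,N,K$ but not on $\ep$. By Lemma \ref{lemlog} and Proposition \ref{propP},
\[
|\nabla_xb|\le C,\qquad b=O_K(\jY^{-2}),\qquad\tilde b=O_K(1),\qquad|Y\p_Y(b-u^B)|\le C_V/\log N .
\]
For $y\in\mathcal Y$ we have $u^B=Q(\Theta-1)=O(Ve^{-c|Y|^2})$. Since $yb=O_K(\ep)$, these bounds give ii), iii) and the first part of i).

On $0\le Y\le L$, the difference $u^a_h-Q-e^{-y}u^B$ tends to zero in $H^2_Y$ when first $\ep\to0$ and then $K\to\infty$. This gives iv). It also gives the rest of i), because $\dv_x(Q+u^B)\to0$ uniformly as $V\to\infty$.

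For v), we subtract \eqref{Eu} and use \eqref{wall} for $U$. This yields
\begin{align*}
e^{y}(f_h+\ep^2\Delta u^E_h)={}&\cP(U+b)+(u^E_h-U)\cdot\nabla_xb+b\cdot\nabla_x(u^E_h-U)+\frac{u_3^E+y\dv_xU}\ep\,\p_Yb\\
&+(e^{-y}-1)\big(b\cdot\nabla_xb-\dv_x\tilde b\,\p_Yb\big)+O_K(\ep),\\
e^{y}(f_3+\ep^2\Delta u^E_3)={}&O_K(\ep),
\end{align*}
where the remainders are measured in $L^2_tL^\infty$. By Taylor's formula and the decay of $b$, every term on the right except $\cP(U+b)$ is $O_K(\ep)$. These terms, and $\ep^2\Delta u^E$, contribute $O_K(\ep^{1/2})$ to $\|\mathfrak f\|_{L^2}$.

Put $h=u^S(t,x,Y/K)-Q$. By \eqref{hyd} and $\cP(Q)=0$,
\[
\cP(U+b)=\cP(Q+u^B)-\p_Y^2h+h\cdot\nabla_xu^B+u^B\cdot\nabla_xh-\Big(\int_0^Y\dv_xh\Big)\p_Yu^B-\Big(\int_0^Y\dv_xu^B\Big)\p_Yh .
\]
We have $|h|\le C_N|Y/K|^2$, and $\|\p_Y^jh\|_{L^2_Y}\le C_NK^{1/2-j}$ for $j=1,2$. So all terms after the first are at most $C_NK^{-1/2}$ in $L^2_Y$.

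The first term vanishes for $Y<L/2$, where $Q+u^B=u^P$. Elsewhere each of its terms has Gaussian decay, by Proposition \ref{propP}. On $\mathcal Y$ it is given explicitly by $\Gamma F^0-\Gamma Q\int_0^L\chi(2Y/L)\dv_xg\,dY$. Its $L^2_{t,Y}$ norm is therefore at most $C_Ve^{-c_0L^2}$, with $c_0$ depending only on $T$. Taking $K$ large and then $\ep$ small proves v). \qed

\end{document}
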